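# FAILURE OF ASYMPTOTIC COMPLETENESS IN Σ FOR DEFOCUSING SHORT RANGE NONLINEAR SCHRÖDINGER EQUATIONS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We consider the Schrödinger equation on $\mathbb R^n$ with the defocusing nonlinearity $|u|^{2\sigma}u$. For $\sigma>1/n$, solutions with finite energy and variance are asymptotically free in $L^2$. A long-standing question is whether they scatter in the space $\Sigma$ of the data. We prove that they need not. If $n\ge3$ and $1/n<\sigma<2/(n+2)$, the asymptotic states of a generic solution have infinite variance, and arbitrarily small data can lose a positive amount of spatial decay. Wave operators in $\Sigma$ do not exist in this range either, so the exponent $2/(n+2)$ of Cazenave and Weissler is optimal. The mechanism is an amplification of sound waves, which we control by a modulated energy.

## 1. INTRODUCTION

Consider the defocusing initial value problem

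$$
i\partial_tu+\frac12\Delta u=|u|^{2\sigma}u,\quad (t,x)\in\mathbb R\times\mathbb R^n,\qquad u_{|t=0}=u_0, \tag{1.1}
$$

where $\sigma>0$, and $\sigma<2/(n-2)$ when $n\ge3$. The natural space for its scattering theory is

$$
\Sigma=\{f\in H^1(\mathbb R^n)\ ;\ xf\in L^2\},\qquad \|f\|_\Sigma=\|f\|_{L^2}+\|\nabla f\|_{L^2}+\|xf\|_{L^2}.
$$

Let $U_0(t)=e^{it\Delta/2}$ and $J(t)=x+it\nabla=U_0(t)xU_0(-t)$. Every $u_0\in\Sigma$ generates a global solution $u\in C(\mathbb R;\Sigma)$ (see [Caz03]). If $\sigma\le1/n$, nontrivial solutions are not asymptotically free ([Str74], [Bar84]). In the short range case $\sigma>1/n$, Tsutsumi and Yajima [TY84] proved that for every $u_0\in\Sigma$ there exist $u_\pm\in L^2$ with

$$
\|U_0(-t)u(t)-u_\pm\|_{L^2}\longrightarrow0\quad\text{as }t\to\pm\infty. \tag{1.2}
$$

The convergence also holds in $H^1$ ([BGTV23]). *Asymptotic completeness in $\Sigma$* is the statement that $u_\pm\in\Sigma$ and that (1.2) holds in $\Sigma$. It is known for

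$$
\sigma\ge\sigma_0(n):=\frac{2-n+\sqrt{n^2+12n+4}}{4n}
$$

([GV79], [Tsu85], [HT87], and [CW92], [NO02] for the endpoint). For $n\ge3$ and $\sigma>2/(n+2)$, Cazenave and Weissler [CW92] proved it for small data, and constructed the wave operators on $\Sigma$. Some smaller powers can be reached if one imposes stronger weights ([GOV94], [NO02]).

Whether the theory in $\Sigma$ extends to all short range powers has been open since these works; see [Caz03], Chapter 7, and [BGTV23]. Conditional results in the scale invariant weighted space are given in [KMMV17]. The closest negative result that we know is due to Lee [Lee21], and concerns the regularity of the scattering maps for the $L^2$ topology. To our knowledge, no short range solution of (1.1) with $u_0\in\Sigma$ and $u_+\notin\Sigma$ was known.

The picture is complete when the repulsive potential $-\omega^2|x|^2/2$ is added to (1.1). Carles proved in [Car03], Theorem 1.3, that for every $\omega>0$ and every $\sigma$ as in (1.1), the wave operators exist on $\Sigma$ and are asymptotically complete. We show that for $\omega=0$, both assertions fail for an interval of short range powers.

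**Theorem 1.1.** *Let $n\ge3$ and $1/n<\sigma<2/(n+2)$. There exist $s\in\,]0,1[$ and $\gamma>0$ with the following property. For every $\delta>0$, there is $u_0\in\Sigma$ with $\|u_0\|_\Sigma<\delta$, such that $\widehat{u_+}$ is compactly supported and*

$$
|x|^su_+\notin L^2(\mathbb R^n),\qquad \limsup_{t\to+\infty}t^{-\gamma}\|J(t)u(t)\|_{L^2}=+\infty .
$$

The failure of scattering in $\Sigma$ is in fact typical.

**Theorem 1.2.** *Let $n\ge3$ and $1/n<\sigma<2/(n+2)$.*

*1. The data $u_0$ such that $xu_+\notin L^2$ and $xu_-\notin L^2$ form a dense $G_\delta$ subset of $\Sigma$. For these data, $\|J(t)u(t)\|_{L^2}\to\infty$ as $t\to\pm\infty$.*

*2. For $u_+$ in a dense $G_\delta$ subset of $\Sigma$, no solution $u\in C(\mathbb R;\Sigma)$ of (1.1) satisfies $\|U_0(-t)u(t)-u_+\|_\Sigma\to0$ as $t\to+\infty$.*

Thus the exponent $2/(n+2)$ cannot be lowered in either result of [CW92]. It is the value of $\sigma$ for which the scale invariant weight

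$$
s_c:=\frac1\sigma-\frac n2
$$

equals one. For weights below $s_c$, the phenomenon occurs in every dimension and for every short range power $\sigma<2/n$. Recall that (1.1) is then globally well-posed in $L^2$ ([Tsu87]). Denote $\mathcal FH^s=\{f\ ;\ \langle x\rangle^sf\in L^2\}$.

**Theorem 1.3.** *Let $n\ge1$, $1/n<\sigma<2/n$, and $0<s\le1$ with $s<s_c$. For $u_0$ in a dense $G_\delta$ subset of $\mathcal FH^s$,*

$$
\limsup_{t\to+\infty}\big\||x|^sU_0(-t)u(t)\big\|_{L^2}=+\infty .
$$

*Remark.* We do not decide asymptotic completeness in $\Sigma$ for large data when $2/(n+2)\le\sigma<\sigma_0(n)$ and $\sigma>1/n$. In particular, the question in $\Sigma$ remains open for $n=1,2$. We have not optimized $s$ and $\gamma$ in Theorem 1.1.

Our construction is suggested by a linear computation. The pseudo-conformal transform sends $t=+\infty$ to $t=0$, exchanges decay and regularity, and turns (1.1) into

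$$
i\partial_tv+\frac12\Delta v=t^{-\beta}|v|^{2\sigma}v,\qquad \beta:=2-n\sigma . \tag{1.3}
$$

We therefore look for a solution which belongs to $H^1$ for $t>0$, but not at $t=0$.

*Example.* Linearize (1.3) around a solution of constant density $\rho_0$. A perturbation $a(t)\cos(kx_1)$ of the density solves

$$
\ddot a+\Big(\sigma\rho_0^\sigma k^2t^{-\beta}+\frac{k^4}4\Big)a=0 .
$$

(For $n=\beta=1$, this linearization is studied in [BV09].) When $\rho_0$ is large, this is a sound wave whose frequency is proportional to $t^{-\beta/2}$ over many periods. Energy divided by frequency is an adiabatic invariant. So the kinetic energy of the wave grows like $t^{-\beta/2}$ as $t$ decreases, until less than one period remains. The total gain is unbounded as $\rho_0\to\infty$.

We place such waves inside small and dense bubbles, whose own energy is small if $s_c>1$. The nonlinear phase in a bubble is large and the nonlinearity is not smooth, so we do not try to approximate $v$ itself. We use a modulated energy, as in [Bre00], [LZ06], and in the work of Alazard and Carles [AC09] on loss of regularity. The small dispersion method of Christ, Colliander and Tao [CCT03] produces growth in the opposite direction, starting from $t=0$. We use it for the second point of Theorem 1.2.

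Section 2 collects the properties of (1.3) that we need. The main construction is carried out in Section 3. We deduce Theorems 1.1 and 1.3 in Section 4, and prove Theorem 1.2 in Section 5.

## 2. REDUCTION TO A BOUNDED TIME INTERVAL

From now on, $1/n<\sigma<2/n$, so that $0<\beta<1$. We set

$$
g(t)=t^{-\beta},\qquad F(\rho)=\frac{\rho^{\sigma+1}}{\sigma+1},
$$

and write $\|\cdot\|$ for the norm of $L^2(\mathbb R^n)$. For $t>0$, define $v$ by

$$
u(t,x)=(it)^{-n/2}e^{i|x|^2/2t}\,\overline v\Big(\frac1t,\frac xt\Big).
$$

Then $u$ solves (1.1) if and only if $v$ solves (1.3), and $u_0\mapsto v(1)$ is a homeomorphism of $\Sigma$ (see [Caz03], Chapter 7). By a solution of (1.3), we mean a solution in $C(]0,\infty[;\Sigma)$. With $\mathcal F$ the unitary Fourier transform,

$$
U_0(-t)v(t)=\overline{\mathcal F\,U_0(-1/t)u(1/t)}. \tag{2.1}
$$

In particular, $\|\nabla v(t)\|=\|J(1/t)u(1/t)\|$, and $U_0(-t)v(t)\to\overline{\widehat{u_0}}$ in $\Sigma$ as $t\to\infty$. By (1.2), $v$ is continuous in $L^2$ up to $t=0$, with

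$$
v(0)=\overline{\widehat{u_+}} .
$$

Let $\rho=|v|^2$, $P=\operatorname{Im}(\bar v\nabla v)$, and $\mathcal E(t)=\frac12\|\nabla v\|^2+g\int F(\rho)$. The usual laws for energy, mass and momentum hold for $H^1$ solutions. They read

$$
\frac{d\mathcal E}{dt}=g'\int F(\rho),\qquad \partial_t\rho+\operatorname{div}P=0, \tag{2.2}
$$

$$
\partial_tP+\operatorname{div}\operatorname{Re}(\nabla v\otimes\nabla\bar v)+\sigma g\nabla F(\rho)=\frac14\nabla\Delta\rho . \tag{2.3}
$$

**Lemma 2.1.** *Let $v$ solve (1.3).*

*1. We have $\|xu_0\|^2\le2\mathcal E(1)$, and for $0<t\le1$,*

$$
\|\nabla v(t)\|^2\le2\mathcal E(1)t^{-\beta},\qquad \|v(t)-v(0)\|_{H^{-1}}\le Ct^{1-\beta}, \tag{2.4}
$$

*where $C$ depends only on an upper bound for $\mathcal E(1)$.*

*2. If the $v_N$ are solutions and $v_N(1)\rightharpoonup v(1)$ weakly in $\Sigma$, then $v_N\to v$ in $C([t,1];L^2)$ for each $t>0$, and $v_N(0)\to v(0)$ in $H^{-1}$.*

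*Proof.* By (2.2), $\mathcal E$ is nonincreasing and $t^\beta\mathcal E$ is nondecreasing. Letting $t\to\infty$ gives the bound on $xu_0$. For $t\le1$, we get the bound on $\nabla v$, as well as $\int F(\rho)\le\mathcal E(1)$. Since $H^1\subset L^{2\sigma+2}$, the equation then gives $\|\partial_tv\|_{H^{-1}}\le Ct^{-\beta}$, and (2.4) follows.

In the second point, $v_N(1)\to v(1)$ in $L^2$ by compact embedding. The flow is continuous in $L^2$ for positive times, and (2.4) holds uniformly in $N$. □

Consequently, the map $v(1)\mapsto\|\nabla v(0)\|\in[0,\infty]$ is lower semicontinuous on $\Sigma$.

The next estimate is needed only in Section 5.

**Lemma 2.2.** *Assume $2\sigma\le1$. Let $v$ solve (1.3), and let $w$ be smooth, Schwartz in $x$, with*

$$
i\partial_tw+\frac12\Delta w=g|w|^{2\sigma}w+S .
$$

*If $\chi:\mathbb R^n\to[0,1]$ is Lipschitz, then $z=v-w$ satisfies*

$$
\Big|\frac d{dt}\|\chi z\|\Big|\le g\|w\|_{L^\infty}^{2\sigma}\|\chi z\|+\|\nabla\chi\cdot\nabla z\|+\|S\| .
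$$

*Proof.* Multiply the equation for $z$ by $\chi^2\bar z$, integrate, and take the imaginary part. The nonlinear terms contribute $g\int\chi^2(|v|^{2\sigma}-|w|^{2\sigma})\operatorname{Im}(w\bar z)$. Since $|a^{2\sigma}-1|\le|a-1|$ for $a\ge0$, we have

$$
\big||v|^{2\sigma}-|w|^{2\sigma}\big|\,|w|\le|w|^{2\sigma}|v-w|. \tag{2.5}
$$

The other terms are estimated by the Cauchy–Schwarz inequality. □

## 3. AMPLIFICATION OF SOUND WAVES

In this section, constants depend only on $n$, $\sigma$ and a few fixed cutoff functions.

We first compare $v$ with an approximate solution of the Euler equations. Let $h(t,x)\ge0$ be a function and $W(t,x)$ a real vector field. Both are assumed smooth for $t>0$, and supported in a fixed ball in $x$. Set $\tilde\rho=h^{1/\sigma}$, and define

$$
\mathcal R=F(\rho)-F(\tilde\rho)-h(\rho-\tilde\rho),\qquad Z=(\nabla-iW)v,\qquad \mathcal H=\frac12\|Z\|^2+g\int\mathcal R .
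$$

Let $\mu=\max(\rho,\tilde\rho)$. By Taylor's formula and homogeneity,

$$
C^{-1}\mu^{\sigma-1}(\rho-\tilde\rho)^2\le\mathcal R\le C\mu^{\sigma-1}(\rho-\tilde\rho)^2 . \tag{3.1}
$$

The errors in the Euler equations are

$$
e_1=\partial_tW+W\cdot\nabla W+g\nabla h,\qquad e_2=\partial_th+W\cdot\nabla h+\sigma h\operatorname{div}W .
$$

Note that $e_2$ vanishes wherever $h$ does. At such points, we set $e_2/\sqrt h=0$.

**Lemma 3.1** (Modulated energy). *Let $e=|e_1|+\sqrt{g/h}\,|e_2|+|\nabla^2W|$. Every solution of (1.3) satisfies*

$$
\frac{d\mathcal H}{dt}\le C\|\nabla W\|_{L^\infty}\mathcal H+C\|e\sqrt\mu\|\sqrt{\mathcal H}.
$$

*Proof.* Expanding the definition,

$$
\mathcal H=\mathcal E-\int W\cdot P+\int\Big(\frac{|W|^2}2-gh\Big)\rho+\sigma g\int F(\tilde\rho).
$$

We differentiate with the help of (2.2) and (2.3). We use that $\sigma\partial F(\tilde\rho)=\tilde\rho\,\partial h$ for any derivative $\partial$, and that

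$$
\operatorname{Re}(\nabla v\otimes\nabla\bar v)=\operatorname{Re}(Z\otimes\bar Z)+W\otimes P+P\otimes W-\rho\,W\otimes W .
$$

This yields

$$
\begin{aligned}
\frac{d\mathcal H}{dt}={}&g'\int\mathcal R-\int\nabla W:\operatorname{Re}(Z\otimes\bar Z)-\frac14\int\nabla\operatorname{div}W\cdot\nabla\rho\\
&-\int(\partial_tW+W\cdot\nabla W)\cdot(P-\rho W)\\
&-g\int\big(\sigma F(\rho)\operatorname{div}W+(\rho-\tilde\rho)\partial_th+P\cdot\nabla h\big).
\end{aligned}
$$

In the last line, write

$$
P\cdot\nabla h=(P-\rho W)\cdot\nabla h+(\rho-\tilde\rho)W\cdot\nabla h+\sigma W\cdot\nabla F(\tilde\rho),
$$

and integrate the final term by parts. Since $F(\rho)-F(\tilde\rho)=\mathcal R+h(\rho-\tilde\rho)$, we obtain

$$
\begin{aligned}
\frac{d\mathcal H}{dt}={}&g'\int\mathcal R-\int\nabla W:\operatorname{Re}(Z\otimes\bar Z)-\sigma g\int\mathcal R\operatorname{div}W\\
&-\frac14\int\nabla\operatorname{div}W\cdot\nabla\rho-\int e_1\cdot(P-\rho W)-g\int e_2(\rho-\tilde\rho).
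\end{aligned}
$$

The first term is nonpositive, and the next two are bounded by $C\|\nabla W\|_{L^\infty}\mathcal H$. For the second line, we have $\nabla\rho=2\operatorname{Re}(\bar vZ)$ and $P-\rho W=\operatorname{Im}(\bar vZ)$, while (3.1) gives $\sqrt h\,|\rho-\tilde\rho|\le C\sqrt{\mu\mathcal R}$. So this line is at most $C\int e\sqrt\mu\,(|Z|+\sqrt{g\mathcal R})$, and the lemma follows. □

We now construct a pair $(h,W)$ whose velocity has size $A\gg1$ at $t=0$, which vanishes at $t=1$, and whose total error is bounded independently of $A$.

Fix $h_0\in C_0^\infty(B(0,1);[0,1])$, equal to one on $B(0,1/2)$, all of whose positive powers are smooth. Fix a real $\chi_0\in C_0^\infty(B(0,1/2))$, equal to one on $B(0,1/4)$. For large $A$, set

$$
k=A^p,\qquad p=\frac{2(4-\beta^2)}{\beta^2},\qquad \psi(x)=\frac1k\chi_0(x)\sin(kx_1). \tag{3.2}
$$

**Lemma 3.2.** *There exists $A_0$ such that for $A\ge A_0$, one can find a pair $(h,W)$, supported in $\{t\le1,\ |x|<1\}$, with the following properties.*

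*1. We have $0\le h\le2$ and $W=d'(t)\nabla\psi$, where $d\in C^1([0,\infty[)$, $d(0)=0$ and $d'(0)=A$. For $t\le1/2$, $h=h_0-\sigma d(t)\Delta\psi$.*

*2. The following estimates hold:*

$$
\int_0^1\|\nabla W\|_{L^\infty}dt\le\frac CA,\qquad \int_0^1\Big\||e_1|+\sqrt{\frac gh}\,|e_2|+\frac1k|\nabla^2W|\Big\|_{L^\infty}dt\le C .
$$

*Proof.* Let $f$ solve $f''+\sigma s^{-\beta}f=0$, with $f(0)=0$ and $f'(0)=1$. It is a multiple of $\sqrt s\,\mathrm J_\nu(2\nu\sqrt\sigma\,s^{1-\beta/2})$, where $\mathrm J_\nu$ is the Bessel function of order $\nu=1/(2-\beta)$. The standard asymptotics of $\mathrm J_\nu$ and $\mathrm J_\nu'$ give

$$
|f'(s)|+s^{-\beta/2}|f(s)|\le C(1+s)^{-\beta/4},\qquad s>0. \tag{3.3}
$$

Define $L=A^{4/\beta}$, $\varepsilon=(A^2L)^{-2/\beta}$ and $t_1=L\varepsilon$. By the choice of $p$,

$$
k^2\varepsilon^{2-\beta}=1,\qquad A^2kt_1=1 .
$$

Let $\theta$ be smooth with values in $[0,1]$, equal to one on $[0,1/2]$ and to zero on $[1,\infty[$. Set

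$$
d(t)=A\varepsilon f(t/\varepsilon)\,\theta(t/t_1),\qquad W=d'\nabla\psi,\qquad h=\theta(t)^2h_0-\sigma d\,\Delta\psi .
$$

The function $d$ is supported in $[0,t_1]\subset[0,1/2]$. From (3.3),

$$
|d'|+\sqrt g\,k|d|\le CA,\qquad k|d|\le CAkt_1=C/A. \tag{3.4}
$$

We also have $|\nabla^m\psi|\le C_mk^{m-1}$. Thus for large $A$, $0\le h\le2$ everywhere, and $h\ge1/2$ on the support of $d\,\psi$. Moreover,

$$
|\nabla W|+k^{-1}|\nabla^2W|\le CAk\,\mathbf 1_{t\le t_1},
$$

and the time integral of the right hand side is $C/A$.

The first error is

$$
e_1=(d''+\sigma gk^2d)\nabla\psi-\sigma gd\,\nabla(\Delta+k^2)\psi+(d')^2\nabla^2\psi\,\nabla\psi+g\theta^2\nabla h_0 .
$$

By the equation for $f$, with $s=t/\varepsilon$,

$$
d''+\sigma gk^2d=\frac A{t_1}\Big(2f'(s)\theta'(s/L)+\frac{f(s)}L\theta''(s/L)\Big).
$$

This is supported in $L/2\le s\le L$. There, (3.3) gives $|f'|+|f|/L\le CL^{-\beta/4}=C/A$. This is the key point: the wave has decayed by a factor $A$ before it is cut off. Using also $|\nabla(\Delta+k^2)\psi|\le Ck$, (3.4) and $A^2k=1/t_1$, we find

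$$
|e_1|\le C\big(t_1^{-1}\mathbf 1_{t\le t_1}+g\big).
$$

In the second error, the terms linear in $d$ cancel:

$$
e_2=2\theta\theta'h_0-\sigma dd'\big(\nabla\psi\cdot\nabla\Delta\psi+\sigma(\Delta\psi)^2\big).
$$

The first term is supported in $t\ge1/2$, where $h=\theta^2h_0$. The second is supported where $h\ge1/2$. Hence (3.4) gives

$$
\sqrt{g/h}\,|e_2|\le C\big(1+A^2k\,\mathbf 1_{t\le t_1}\big).
$$

Since $\beta<1$, these bounds have integrals $O(1)$ over $]0,1]$. □

We next rescale this pair. Given $A\ge A_0$, $k=A^p$ and a frequency $V\ge k$, set

$$
\ell=\frac kV,\qquad \tau=\frac\ell V,\qquad H=V^2\tau^\beta,\qquad M=H^{1/2\sigma}\ell^{n/2}=k^{1/\sigma}V^{-s_c}. \tag{3.5}
$$

The *bubble* with parameters $(A,V)$ and center $x_0$ is the function

$$
\phi(x)=\big(Hh_0(y)\big)^{1/2\sigma}\exp\big(iA\chi_0(y)\sin(ky_1)\big),\qquad y=\frac{x-x_0}\ell .
$$

Its $L^2$ norm is a fixed multiple of $M$, and its gradient has size $AVM$. The next result states that it is reached from data of size $VM$ only.

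**Proposition 3.3.** *Let $(\phi_j)_{j\ge1}$ be a finite or infinite family of bubbles, with parameters $(A_j,V_j)$ and centers $x_j$. Assume that the balls $B(x_j,\ell_j)$ are disjoint and contained in $B(0,1)$, and that*

$$
\sum_j\frac1{A_j}\le1,\qquad \Lambda:=\sum_j2^{j/\sigma}V_jM_j<\infty .
$$

*Then (1.3) has a solution such that*

$$
v(0)=\sum_j\phi_j,\qquad \sqrt{\mathcal E(1)}+\|v(1)\|_\Sigma\le C\Lambda .
$$

*Moreover, if $A_0$ is large enough, then for $0<s\le1$ and every $j$,*

$$
\|v(0)\|_{\dot H^s}\ge C^{-1}(A_jV_j)^sM_j . \tag{3.6}
$$

*Proof.* **Step 1. Scaling.** Let $(h,W)$ be given by Lemma 3.2 with $A=A_j$, and set

$$
(h_j,W_j)(t,x)=(H_jh,V_jW)\Big(\frac t{\tau_j},\frac{x-x_j}{\ell_j}\Big).
$$

By (3.5), this scaling multiplies $e_1$ and $\sqrt{g/h}\,e_2$ by $V_j/\tau_j$. It multiplies $\nabla^2W$ by $V_j/\ell_j^2=V_j/(k_j\tau_j)$, and $\nabla W$ by $1/\tau_j$. So the error $e^{(j)}$ attached to $(h_j,W_j)$ by Lemma 3.1 satisfies

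$$
\int_0^{\tau_j}\|e^{(j)}\|_{L^\infty}dt\le CV_j,\qquad \int_0^{\tau_j}\|\nabla W_j\|_{L^\infty}dt\le\frac C{A_j}. \tag{3.7}
$$

The pair vanishes for $t\ge\tau_j$, and $\tau_j\le1$.

**Step 2. A uniform estimate.** Fix $N$, and now let $(h,W)=\sum_{j\le N}(h_j,W_j)$. We have $W=\nabla\Phi$, where $\Phi$ is the sum of the rescaled phases $d'\chi_0\sin(ky_1)$. Let $v_N$ be the solution of (1.3) equal to $h^{1/2\sigma}e^{i\Phi}$ at a time $t_N\in\,]0,1/N]$. At that time, $\mathcal R=0$ and $|Z|=|\nabla h^{1/2\sigma}|$. By the first point of Lemma 3.2, we can choose $t_N$ so small that

$$
\Big\|v_N(t_N)-\sum_{j\le N}\phi_j\Big\|\le\frac\Lambda N,\qquad \mathcal H(t_N)\le C\sum_j\frac{M_j^2}{\ell_j^2}\le C\Lambda^2 .
$$

On $B(x_j,\ell_j)$, we have $h\le2H_j$. By (3.1), $\mathcal R\ge C^{-1}\mu^{1+\sigma}$ there as soon as $\mu^\sigma\ge4H_j$. Hence for $0<\eta\le1$,

$$
\mu\le\eta^2\frac{\mathcal R}{H_j}+C\eta^{-2/\sigma}H_j^{1/\sigma}\quad\text{on }B(x_j,\ell_j).
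$$

Take $\eta=2^{-j}$. Since $gH_j\ge V_j^2$ for $t\le\tau_j$, we infer

$$
\|e^{(j)}\sqrt\mu\|\le C\|e^{(j)}\|_{L^\infty}\Big(\frac{2^{-j}}{V_j}\sqrt{\mathcal H}+2^{j/\sigma}M_j\Big).
$$

The supports are disjoint, so the error of $(h,W)$ is $\sum_{j\le N}e^{(j)}$. Lemma 3.1 gives

$$
\frac d{dt}\sqrt{\mathcal H}\le C\sum_{j\le N}\Big(\|\nabla W_j\|_{L^\infty}+\frac{2^{-j}}{V_j}\|e^{(j)}\|_{L^\infty}\Big)\sqrt{\mathcal H}+C\sum_{j\le N}2^{j/\sigma}M_j\|e^{(j)}\|_{L^\infty}.
$$

By (3.7), the coefficient of $\sqrt{\mathcal H}$ has integral at most $C$, and the last sum has integral at most $C\Lambda$. Gronwall's lemma yields $\mathcal H(1)\le C\Lambda^2$. At $t=1$, both $h$ and $W$ vanish, so $\mathcal E(1)=\mathcal H(1)$.

From (2.2), $\frac d{dt}\|xv_N\|\le\|\nabla v_N\|$. Since $v_N(t_N)$ is supported in the unit ball, (2.4) and the conservation of mass give $\|v_N(1)\|_\Sigma\le C\Lambda$.

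**Step 3. Conclusion.** Along a subsequence, $v_N(1)$ converges weakly in $\Sigma$. Let $v$ be the solution whose value at $t=1$ is the limit. It satisfies the same bounds. By Lemma 2.1, $v_N(0)\to v(0)$ and $v_N(0)-v_N(t_N)\to0$ in $H^{-1}$. Therefore $v(0)=\sum_j\phi_j$.

To prove (3.6), let $a=(1/(A_jV_j),0,\dots,0)$. On $B(x_j,\ell_j/8)$, with $y=(x-x_j)/\ell_j$,

$$
|v(0,x+a)-v(0,x)|=H_j^{1/2\sigma}\big|e^{i\cos(k_jy_1)}-1+O(1/A_j)\big| .
$$

For $A_0$ large, the $L^2$ norm of this function on that ball is at least $M_j/C$. By Plancherel's formula, it is at most $2|a|^s\|v(0)\|_{\dot H^s}$. □

## 4. LOSS OF LOCALIZATION

*Proof of Theorem 1.1.* Here $s_c>1$. For a large number $A_*$, choose

$$
A_j=16^{j/\sigma}A_*,\qquad V_j=A_j^\kappa,\qquad \kappa=\frac{p/\sigma+1/2}{s_c-1}.
$$

By (3.5), $V_jM_j=A_j^{-1/2}$, so $\Lambda\le CA_*^{-1/2}$. Since $s_c-1<1/\sigma$, we have $V_j\ge k_jA_j^{\sigma/2}$, hence $\ell_j\le4^{-j}$. The balls can therefore be placed disjointly along a diameter of $B(0,1)$.

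Let $v$ be given by Proposition 3.3, and let $u$ be the corresponding solution of (1.1). Then $\widehat{u_+}$ is compactly supported, and $\|u_0\|_\Sigma<\delta$ if $A_*$ is large. From (3.6),

$$
\||x|^su_+\|=\|v(0)\|_{\dot H^s}\ge C^{-1}A_j^{\,s-1/2-\kappa(1-s)}\quad\text{for all }j .
$$

This is infinite for any fixed $s$ with $(\kappa+1/2)/(\kappa+1)<s<1$.

Now let $0<\gamma<(1-\beta)(1-s)/(1+s)$. Suppose that $\|J(t)u(t)\|=O(t^\gamma)$ as $t\to+\infty$. Then $\|v(t)\|_{H^1}\le Ct^{-\gamma}$ for $t\le1$. Interpolating with the $H^{-1}$ bound in (2.4),

$$
\|v(t)-v(t/2)\|_{H^s}\le Ct^{\left((1-\beta)(1-s)-\gamma(1+s)\right)/2}.
$$

The exponent is positive. Summing over dyadic times gives $v(0)\in H^s$, a contradiction. □

*Proof of Theorem 1.3.* For $T\in\mathbb N$, let

$$
\mathcal N_T(u_0)=\sup_{t\ge T}\||x|^sU_0(-t)u(t)\| .
$$

This function is lower semicontinuous on $\mathcal FH^s$, because the flow is continuous in $L^2$. By Baire's theorem, it suffices to show that it is unbounded on every ball.

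Apply Proposition 3.3 to a single bubble, with $V^{s_c-s}=k^{1/\sigma}A^{s/2}$. Then $V\ge k$ and $V^sM=A^{-s/2}$. Let $u^\sharp$ be the corresponding solution of (1.1). We have $\|u_0^\sharp\|\le CM$, and $\|xu_0^\sharp\|\le CVM$ by Lemma 2.1. Hölder's inequality and (3.6) give

$$
\|u_0^\sharp\|_{\mathcal FH^s}\le CA^{-s/2},\qquad \mathcal N_T(u_0^\sharp)\ge\||x|^su_+^\sharp\|\ge C^{-1}A^{s/2}.
$$

Let $u_0\in\mathcal FH^s$ be arbitrary, with solution $u$, and consider the Galilean transforms

$$
u^\xi(t,x)=e^{ix\cdot\xi-it|\xi|^2/2}u(t,x-t\xi).
$$

Let $(q,r)$ be the admissible pair with $r=2\sigma+2$. On bounded time intervals, $|u^\sharp|^{2\sigma}|u^\xi|+|u^\sharp||u^\xi|^{2\sigma}$ tends to zero in $L^{q'}_tL^{r'}_x$ as $|\xi|\to\infty$, by dominated convergence. By the Strichartz estimates, the solution with datum $u_0^\sharp+e^{ix\cdot\xi}u_0$ is thus $u^\sharp+u^\xi+o(1)$ in $L^2$. In particular, it converges weakly to $u^\sharp(t)$ at each time.

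Multiplication by $e^{ix\cdot\xi}$ preserves both $\mathcal N_T$ and the norm of $\mathcal FH^s$. Therefore

$$
\liminf_{|\xi|\to\infty}\mathcal N_T\big(u_0+e^{-ix\cdot\xi}u_0^\sharp\big)\ge\mathcal N_T(u_0^\sharp)\ge C^{-1}A^{s/2},
$$

while these data lie within $CA^{-s/2}$ of $u_0$. We conclude by letting $A\to\infty$. □

## 5. GENERIC DATA IN Σ

In this section, $n\ge3$ and $1/n<\sigma<2/(n+2)$. In particular, $2\sigma<1$ and $1<s_c<n/2$.

Galilean transforms are not uniformly bounded on $\Sigma$, so the previous argument does not apply. We add instead many small copies of one fixed solution. The first point of Theorem 1.2 will follow from the next statement.

**Proposition 5.1.** *The map $v(1)\mapsto\|\nabla v(0)\|$ is unbounded on every ball of $\Sigma$.*

*Proof.* Fix a solution $v^0$ of (1.3), $\delta\in\,]0,1[$ and $A>0$. We construct a solution $v$ with

$$
\|v(1)-v^0(1)\|_\Sigma\le6\delta,\qquad \|\nabla v(0)\|\ge\delta A/2 .
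$$

By Theorem 1.1, lower semicontinuity and density, there is a Schwartz datum for (1.1), of norm less than one in $\Sigma$, such that the associated solution $b$ of (1.3) has $\|\nabla b(0)\|>A+1$. By (2.1), there is $\varphi\in\mathcal S(\mathbb R^n)$ with $\|\varphi\|_\Sigma\le1$ and

$$
\|b(t)-U_0(t)\varphi\|\to0\quad\text{as }t\to\infty. \tag{5.1}
$$

Fix a vector field $\Xi\in C_0^\infty$ such that $\|\Xi\|=1$ and $|\langle b(0),\operatorname{div}\Xi\rangle|>A+1$. Constants may now depend on all these choices, but not on the parameters $\varepsilon$ and $R$ introduced below, unless indicated.

**Step 1. The perturbation.** For small $\varepsilon>0$, let $N=\lfloor\delta^2\varepsilon^{2-2s_c}\rfloor$. Then $N\to\infty$ as $\varepsilon\to0$, and $N\le\varepsilon^{2-n}$. Choose points $x_1,\dots,x_N$ in $\{2/\varepsilon\le|x|\le3/\varepsilon\}$, at mutual distances at least $c\varepsilon^{-1}N^{-1/n}$. This distance tends to infinity. Consider the free solution

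$$
w(t,x)=\varepsilon^{1/\sigma-n}\sum_{j=1}^N\big(U_0(t/\varepsilon^2)\varphi\big)\Big(\frac{x-x_j}\varepsilon\Big).
$$

Each term has $L^2$ norm $\varepsilon^{s_c}\|\varphi\|$. At $t=0$, the overlaps between different terms are smaller than any power of $\varepsilon$. Hence

$$
\varepsilon^{-1}\|w\|\le\delta+o(1),\qquad \|\nabla w\|\le\delta+o(1),\qquad \|xw(0)\|\le3\delta+o(1),
$$

and $\|w(1)\|_\Sigma\le6\delta$ for small $\varepsilon$.

For $t\ge1$, $U_0(t)\varphi$ and its gradient are bounded by $Ct^{-n/2}(1+|x|/t)^{-n-1}$. Summing over the separated points $x_j$, we get for $\varepsilon^2\le t\le1$,

$$
\|w(t)\|_{L^\infty}+\varepsilon\|\nabla w(t)\|_{L^\infty}\le C\varepsilon^{1/\sigma}t^{-n/2}(1+Nt^n)\le C\big(\varepsilon^{1/\sigma}t^{-n/2}+\varepsilon^2\big). \tag{5.2}
$$

Let $v$ solve (1.3) with $v(1)=v^0(1)+w(1)$, and set $z=v-w$. The bounds (2.4) hold uniformly in $\varepsilon$.

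**Step 2. The linear régime.** We claim that for each $R\ge1$,

$$
\limsup_{\varepsilon\to0}\ \varepsilon^{-1}\|z(R\varepsilon^2)\|_{L^2(|x|>1/\varepsilon)}\le\frac CR . \tag{5.3}
$$

We first check that $z(t)\to v^0(t)$ in $H^1$ for fixed $t\in\,]0,1]$. By Lemma 2.1, $v\to v^0$ in $C([t,1];L^2)$, hence also in $C([t,1];L^{2\sigma+2})$. The energy law (2.2) then shows that $\|\nabla v(t)\|^2-\|\nabla v(1)\|^2$ converges to the same quantity for $v^0$. Next, $\|\nabla w\|$ is constant in time, and

$$
\Big|\frac d{dt}\langle\nabla v,\nabla w\rangle\Big|\le Cg\|v\|^{2\sigma}\|\nabla v\|\,\|\nabla w\|_{L^{2/(1-2\sigma)}} .
$$

By (5.2) and interpolation, this tends to zero uniformly on $[t,1]$. Since $z(1)=v^0(1)$, it follows that $\|\nabla z(t)\|\to\|\nabla v^0(t)\|$. Together with the convergence in $L^2$, this gives convergence in $H^1$.

By (2.4) and dominated convergence, we deduce

$$
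\int_0^1\|\nabla z(t)\|_{L^2(|x|>1/2\varepsilon)}\,dt\to0 .
$$

Apply Lemma 2.2 on $[R\varepsilon^2,1]$, with $\chi=\min(1,(2\varepsilon|x|-1)_+)$ and $S=-g|w|^{2\sigma}w$. The term containing $\nabla\chi$ has integral $o(\varepsilon)$. Since $v^0(1)\in\Sigma$, we also have $\|\chi z(1)\|=o(\varepsilon)$. Finally, (5.2) gives

$$
\int_{R\varepsilon^2}^1g\|w\|_{L^\infty}^{2\sigma}dt\le C\int_{R\varepsilon^2}^1\Big(\frac{\varepsilon^2}{t^2}+\varepsilon^{4\sigma}g\Big)dt\le\frac CR+o(1).
$$

As $\|w\|\le C\varepsilon$, Gronwall's lemma yields (5.3).

**Step 3. Selection of copies.** The functions

$$
b_j(t,x)=\varepsilon^{n-1/\sigma}v(\varepsilon^2t,x_j+\varepsilon x)
$$

solve (1.3). For $m=1,2,3$, denote $B_m=B(0,m/\varepsilon)$. The balls $B(x_j,3)$ are disjoint and contained in $\{|x|>1/\varepsilon\}$, and $N\varepsilon^{2s_c}\sim\delta^2\varepsilon^2$. So for fixed $R$ and small $\varepsilon$, (5.3) gives

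$$
\frac1N\sum_j\|b_j(R)-U_0(R)\varphi\|_{L^2(B_3)}^2\le\frac C{R^2}.
$$

Similarly, Minkowski's inequality and (2.4) give

$$
\frac1N\sum_j\Big(\varepsilon\int_0^R\|\nabla b_j\|_{L^2(B_3)}dt\Big)^2\le\frac C{\varepsilon^2}\Big(\int_0^{R\varepsilon^2}\|\nabla v\|\,dt\Big)^2\le C_R\,\varepsilon^{2-2\beta}.
$$

By Chebyshev's inequality, at least half of the indices $j$ satisfy

$$
\|b_j(R)-U_0(R)\varphi\|_{L^2(B_3)}\le\frac CR,\qquad \varepsilon\int_0^R\|\nabla b_j\|_{L^2(B_3)}dt\le\varepsilon^{(1-\beta)/2}. \tag{5.4}
$$

Fix such an index. Apply Lemma 2.2 to $b_j$, with $w=0$ and a cutoff between $B_2$ and $B_3$. For $R$ large and $\varepsilon$ small, it gives $\|b_j(t)\|_{L^2(B_2)}\le2$ on $[0,R]$. Since $2\sigma+1\le2$, the equation implies

$$
\Big|\frac d{dt}\langle b_j,\operatorname{div}\Xi\rangle\Big|\le Cg(t),\qquad 0<t\le1,
$$

and the same holds for $b$. We can thus fix $t_0>0$, independent of $R$, $\varepsilon$ and $j$, such that each of these two pairings varies by at most $1/4$ on $[0,t_0]$.

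**Step 4. The nonlinear régime.** Let $\chi_1$ be a smooth cutoff at scale $1/\varepsilon$, equal to one on $B_1$ and supported in $B_2$. Set $\zeta=\chi_1b_j-b$. By (2.5),

$$
\Big|i\partial_t\zeta+\frac12\Delta\zeta\Big|\le G\big(|\zeta|+\mathbf 1_{B_1^c}|b|\big)+|S_1|,
$$

where

$$
G=g\big(\mathbf 1_{B_2}|b_j|^{2\sigma}+|b|^{2\sigma}\big),\qquad S_1=\nabla\chi_1\cdot\nabla b_j+\frac12b_j\Delta\chi_1 .
$$

We use the admissible pair $(q,r)=(4/(n\sigma),2/(1-\sigma))$, for which

$$
\frac1{r'}=\frac1r+\sigma,\qquad \frac1{q'}=\frac1q+\frac\beta2 .
$$

We have $\|G(t)\|_{L^{1/\sigma}}\le Ct^{-\beta}$. So $G$ is bounded in $L^{2/\beta}([t_0,R];L^{1/\sigma})$, independently of $R$. Split $[t_0,R]$ into a bounded number of intervals on which this norm is small. The Strichartz estimates give

$$
\|\zeta(t_0)\|\le C\Big(\|\zeta(R)\|+\|\mathbf 1_{B_1^c}b\|_{L^q([t_0,R];L^r)}+\|S_1\|_{L^1([t_0,R];L^2)}\Big).
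$$

For fixed $R$, the last two terms tend to zero with $\varepsilon$, uniformly over the indices satisfying (5.4). Moreover,

$$
\|\zeta(R)\|\le C/R+\|b(R)-U_0(R)\varphi\|+o(1).
$$

In view of (5.1), we may choose $R$ large, and then $\varepsilon$ small, so that $|\langle\zeta(t_0),\operatorname{div}\Xi\rangle|\le1/2$. With Step 3, this gives $|\langle b_j(0),\operatorname{div}\Xi\rangle|\ge A$.

Thus, if $v(0)\in H^1$, then $\|\nabla b_j(0)\|_{L^2(B_1)}\ge A$ for at least $N/2$ indices. Scaling back,

$$
\|\nabla v(0)\|^2\ge\frac N2\varepsilon^{2s_c-2}A^2\ge\frac{\delta^2A^2}4 . \qquad\square
$$

*Proof of Theorem 1.2.* By Proposition 5.1 and lower semicontinuity, the sets $\{u_0\ ;\ \|xu_+\|>m\}$, $m\in\mathbb N$, are open and dense in $\Sigma$. The same holds for $u_-$, by the symmetry $u(t)\mapsto\bar u(-t)$. Baire's theorem shows that the data with $xu_\pm\notin L^2$ form a dense $G_\delta$ set. For these data, (1.2) and Fatou's lemma imply $\|J(t)u(t)\|\to\infty$. This proves the first point.

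For the second point, let $\mathcal K_m$ be the set of values $v(0)$ of solutions of (1.3) such that

$$
\sup_{0<t\le1}\|v(t)\|_\Sigma\le m .
$$

By Lemma 2.1, it is a closed subset of $\Sigma$. By (2.1), if $U_0(-t)u(t)\to u_+$ in $\Sigma$, then $\overline{\widehat{u_+}}\in\mathcal K_m$ for some $m\in\mathbb N$. So it suffices to show that $\mathcal K_m$ has empty interior. We use the small dispersion method of [CCT03].

Suppose that $\mathcal K_m$ contains a ball of radius $2\delta$, centered at some $\phi_0\in C_0^\infty$. Choose $x_0$ such that $\phi_0=0$ on $B(x_0,2)$. Let $a$ be the positive multiple of $h_0$ with $\|\nabla a\|=\delta$, and set

$$
a_\ell(x)=\ell^{1-n/2}a\Big(\frac{x-x_0}\ell\Big).
$$

Since $\|a_\ell\|_\Sigma\to\delta$ as $\ell\to0$, we have $\phi_0+a_\ell\in\mathcal K_m$ for small $\ell$. Let $v_\ell$ be a corresponding solution. Fix $\Theta>0$, and define

$$
w_\ell=a_\ell\exp\Big(-i\frac{t^{1-\beta}}{1-\beta}a_\ell^{2\sigma}\Big),\qquad t_\ell^{1-\beta}=(1-\beta)\Theta\,\ell^{(n-2)\sigma}.
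$$

The assumption $\sigma<2/(n+2)$ means that $(n-2)\sigma>2(1-\beta)$, so $t_\ell=o(\ell^2)$.

The function $w_\ell$ satisfies the hypothesis of Lemma 2.2 with $S=\Delta w_\ell/2$. On $[0,t_\ell]$, the quantities $\|\nabla w_\ell\|$, $\ell\|\Delta w_\ell\|$ and $\int_0^{t_\ell}g\|w_\ell\|_{L^\infty}^{2\sigma}$ are bounded independently of $\ell$. Take a fixed cutoff $\chi$, equal to one on $B(x_0,1)$ and supported in $B(x_0,2)$. Then $\chi(v_\ell-w_\ell)$ vanishes at $t=0$, and Lemma 2.2 gives

$$
\|\chi(v_\ell-w_\ell)(t_\ell)\|\le Ct_\ell/\ell=o(\ell).
$$

Hence $\ell^{n/2-1}v_\ell(t_\ell,x_0+\ell\,\cdot)$ converges in $L^2_{\rm loc}$ to $ae^{-i\Theta a^{2\sigma}}$. The gradients of these functions have $L^2$ norm at most $m$, so

$$
2\sigma\Theta\,\|a^{2\sigma}\nabla a\|\le\big\|\nabla\big(ae^{-i\Theta a^{2\sigma}}\big)\big\|\le m .
$$

This is false for large $\Theta$, and the proof is complete. □
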